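\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\def\la{\langle}
\def\ra{\rangle}
\def\C{{\mathbf C}}
\def\Di{{\mathbf D}}
\def\T{{\mathbf T}}
\def\B{{\mathbf B}}
\def\1{{\mathbf 1}}
\def\Cc{{\mathcal C}}
\DeclareMathOperator{\psh}{PSH}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Twisted truncations and bounded subsolutions]
{Twisted truncations and the bounded subsolution problem on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every compact K\"ahler manifold $(X,\omega)$ of dimension $n\geq 2$
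we construct a measure that is locally dominated by Monge-Amp\`ere
measures of continuous plurisubharmonic (psh) functions, but whose
global Monge-Amp\`ere potential is unbounded on every open set. This
answers a question of Ko\l odziej in the negative. The measure can be
chosen with density arbitrarily close to $1$ with respect to
$(dd^cu+\omega)^n$, where $u$ is continuous.

We also prove that the Monge-Amp\`ere measures of bounded $\omega$-psh
functions do not form a convex set, and that the Monge-Amp\`ere
measure of a generic continuous $\omega$-psh function has a bounded
potential in no cohomology class other than $[\omega]$. The proofs
place twisted truncations, of the kind studied by Andersson, Witt
Nystr\"om, and Wulcan, along long analytic discs.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension
$n$, and let $\mu$ be a positive measure on $X$ of total mass
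$\int_X\omega^n$ that does not charge pluripolar sets. Guedj-Zeriahi
\cite{GZ} proved that the Monge-Amp\`ere equation
\begin{equation}\label{ma}
\la dd^c\varphi+\omega\ra^n=\mu
\end{equation}
has an $\omega$-plurisubharmonic ($\omega$-psh) solution,
$\varphi\in\psh(X,\omega)$, and Dinew \cite{Din} proved that it is
unique up to a constant. The left hand side is the non-pluripolar
Monge-Amp\`ere measure. For bounded $\varphi$ it is the measure
$(dd^c\varphi+\omega)^n$ of Bedford-Taylor \cite{BT1}. A basic problem
is to decide for which $\mu$ the solution is bounded. By Ko\l odziej
\cite{K98} it is so, for instance, if $\mu$ has a density in $L^p$,
$p>1$.

For the Dirichlet problem in a strictly pseudoconvex domain in $\C^n$
the subsolution theorem of Ko\l odziej \cite{K95} gives an answer:
there is a bounded solution as soon as there is a bounded subsolution.
Ko\l odziej asked for the compact version, see \cite[Question~15]{DGZ}:
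\begin{quote}
\emph{If $\mu$ is locally dominated by Monge-Amp\`ere measures of
bounded psh functions, is the solution to \eqref{ma} bounded?}
\end{quote}
The hypothesis amounts to saying that $\mu\leq A(dd^cu+\omega)^n$ for
a constant $A$ and a bounded $u\in\psh(X,\omega)$. The difficulty is
the constant, which cannot be absorbed into $u$ without changing the
cohomology class. The answer is positive when $n=1$, since then the
equation is linear. By \cite{DDGHKZ} it is also positive if $u$ is
H\"older continuous. An approach to the general case was proposed in
\cite{K05}, but according to \cite[Section~2.3]{DGZ} it contains a
gap, and we do not know of an earlier answer in any dimension
$n\geq2$.

We show that the answer is negative on every $X$ of dimension at least
two. Let us say that a function is \emph{nowhere locally bounded} if
it is unbounded on each non-empty open set.

\begin{thm}\label{thmA}
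Let $(X,\omega)$ be a compact K\"ahler manifold of dimension
$n\geq2$. There is a continuous $u\in\psh(X,\omega)$, with
$(dd^cu+\omega)^n$ absolutely continuous with respect to $\omega^n$,
such that the following holds. For each $A>1$ there is a measure $\mu$
of mass $\int_X\omega^n$ with
\[
A^{-1}(dd^cu+\omega)^n\leq\mu\leq A(dd^cu+\omega)^n,
\]
for which the solution to \eqref{ma} is nowhere locally bounded.
\end{thm}

Note that one can allow neither $n=1$ nor $A=1$, and that $u$ cannot
be H\"older continuous. By \cite{K95}, $\mu$ is locally the
Monge-Amp\`ere measure of a bounded psh function. Thus having a
bounded potential is not a local property of a measure.

\smallskip

Such functions $u$ are in fact typical. Let $\Cc(X,\omega)$ be the
complete metric space of continuous $\omega$-psh functions with the
uniform distance. A property is \emph{generic} in a complete metric
space if it holds on a dense $G_\delta$-set.

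It was pointed out in \cite{DGZ} that a positive answer to Ko\l
odziej's question would make the set of Monge-Amp\`ere measures of
bounded $\omega$-psh functions convex. This weaker statement fails as
well.

\begin{thm}\label{thmB}
Assume that $n\geq2$. For a generic pair
$(u_1,u_2)\in\Cc(X,\omega)^2$ and every $t\in(0,1)$, the solution to
\eqref{ma} with
\[
\mu=(1-t)(dd^cu_1+\omega)^n+t(dd^cu_2+\omega)^n
\]
is nowhere locally bounded.
\end{thm}

A measure with density in $L^p$ has a bounded potential in every
K\"ahler class of the right volume. Generically the opposite happens.

\begin{thm}\label{thmC}
Assume that $n\geq2$. A generic $u\in\Cc(X,\omega)$ has the following
property. If $\theta$ is a smooth closed real $(1,1)$-form and $\psi$
is a bounded $\theta$-psh function such that
$(dd^c\psi+\theta)^n=(dd^cu+\omega)^n$, then
$dd^c\psi+\theta=dd^cu+\omega$.
\end{thm}

All three results come from one estimate. Given a smooth closed real
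$(1,1)$-form $\gamma$, let
\[
V_\gamma=\sup\{v\in\psh(X,\gamma): v\leq0\},
\]
where $V_\gamma\equiv-\infty$ if there are no $\gamma$-psh functions.
Moreover, let $\psi_*$ denote the largest lower semicontinuous
minorant of $\psi$, with values in $[-\infty,\infty)$.

\begin{thm}\label{thmD}
Assume that $n\geq2$ and that $\omega_1,\ldots,\omega_m$ are K\"ahler
forms on $X$. For a generic
$(u_1,\ldots,u_m)\in\prod_i\Cc(X,\omega_i)$ the measures
$\mu_i=(dd^cu_i+\omega_i)^n$ have the following property. For each
$\epsilon>0$ there is a Borel set $E$, with $\mu_i(E)<\epsilon$ for all
$i$, such that if $\theta$ is a smooth closed real $(1,1)$-form,
$\psi\in\psh(X,\theta)$, and
\begin{equation}\label{dom}
\la dd^c\psi+\theta\ra^n\geq\1_E\,\mu_i,\quad i=1,\ldots,m,
\end{equation}
then
\begin{equation}\label{est}
\psi_*\leq V_{\gamma}+O(1),\quad\text{where }
\gamma=\theta-\omega_1-\cdots-\omega_m.
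\end{equation}
There are tuples with this property for which all $\mu_i$ are
absolutely continuous.
\end{thm}

Note that if $V_\gamma$ is bounded, then $\psi=V_\gamma+u_1+\cdots+u_m$
is a bounded $\theta$-psh function satisfying \eqref{dom}. Theorem
\ref{thmD} therefore determines exactly the classes $[\theta]$ in which
\eqref{dom} has a bounded solution: they are those for which
$[\gamma]$ contains a closed positive current with bounded potentials.

\smallskip

Our construction is related to an idea from the work of Andersson-Witt
Nystr\"om-Wulcan \cite{AWW}. Using the locality of the Monge-Amp\`ere
operator, they showed that when a singular psh function $u$ is
truncated against a second psh function $v$, the measure
$(dd^c\max(u,v-\ell))^n$ picks up the singular parts of the lower
degree currents of $u$, multiplied by powers of $dd^cv$, see
\cite[Theorem~1.5]{AWW}. For analytic singularities this goes back to
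\cite{ABW,B}. For instance, if $(\zeta,w)\in\C\times\C^{n-1}$ and
$v=v(\zeta)$ is smooth and subharmonic, then
\begin{equation}\label{twist}
\big(dd^c\max(\delta\log|w|^2,v-\ell)\big)^n\to
\delta^{n-1}[w=0]\wedge dd^cv,\quad\ell\to\infty.
\end{equation}
Thus a twisted truncation records $dd^cv$ along a curve in a measure
of arbitrarily small mass. By the comparison principle, a function
whose Monge-Amp\`ere measure dominates this small measure has to drop
along the curve by as much as $v$ does.

We take for $v$ a potential of $\omega$ along a long analytic disc in
$X$. After a lacunary reparametrization of the disc, $v$ becomes a sum
of many small terms that live at separate scales. We truncate against
each term, and by locality we can modify the truncations so that they
add up to a uniformly small perturbation of $v$. The drops that they
force, however, accumulate. In the class $[\omega]$ the total drop is
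exactly compensated by the potential of $\omega$, but in a smaller
class it is not. The long discs are supplied by the theory of Poletsky
\cite{P} and Rosay \cite{R}, in the form given by Magn\'usson
\cite{M}. The reparametrization combines the high frequency
perturbations used in that theory with the scheme of Aleksandrov's
construction of inner functions \cite{Al}.

\smallskip

Section \ref{secnp} contains background on the non-pluripolar
Monge-Amp\`ere measure and a stable form of the comparison principle.
The truncations are introduced in Section \ref{sectrunc} and the discs
in Section \ref{secdisc}. In Section \ref{secpert} we combine them into
a perturbation of given K\"ahler forms, and in Section \ref{secgen} we
deduce Theorems \ref{thmA}--\ref{thmD}.

\section{The non-pluripolar Monge-Amp\`ere measure}\label{secnp}

From now on $n\geq2$. We normalize $d^c$ so that $dd^c\log|\zeta|^2$ is
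the unit point mass at $0\in\C$. For the Bedford-Taylor theory of
bounded psh functions, Richberg's approximation theorem, and
regularized maxima, see \cite{BT1} and \cite[Chapters I and III]{D}.

If $\psi$ is psh, then
\[
\la dd^c\psi\ra^n=\lim_{\ell\to\infty}
\1_{\{\psi>-\ell\}}\big(dd^c\max(\psi,-\ell)\big)^n.
\]
This measure is unchanged when a pluriharmonic function is added to
$\psi$, so $\la dd^c\psi+\theta\ra^n$ can be defined through local
potentials of $\theta$, see \cite{BT2,BEGZ}. If $\Psi$ is a bounded psh
function, then locality in the plurifine topology gives
\begin{equation}\label{local}
\1_{\{\psi>\Psi\}}\big(dd^c\max(\psi,\Psi)\big)^n=
\1_{\{\psi>\Psi\}}\la dd^c\psi\ra^n.
\end{equation}

We need Xing's version of the comparison principle,
\cite[Lemma~1]{X}. Let $u,v,b$ be bounded psh functions on a bounded
domain $\Omega\subset\C^n$ such that $0\leq b\leq1$ and
$\liminf(u-v)\geq0$ at $\partial\Omega$. Then
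\begin{equation}\label{xing}
\frac1{(n!)^2}\int_{\{u<v\}}(v-u)^n(dd^cb)^n+
\int_{\{u<v\}}(1-b)(dd^cv)^n\leq\int_{\{u<v\}}(1-b)(dd^cu)^n.
\end{equation}
It implies that the comparison principle survives uniformly small
changes of a dominating potential. For related stability results, see
\cite{CK}.

\begin{lma}\label{stable}
Let $\Omega\subset\C^n$ be a bounded domain. Assume that
$\Psi\in\psh(\Omega)$ is continuous on $\overline\Omega$, that
$(dd^c\Psi)^n$ has compact support, and that $U$ is a bounded psh
function on $\Omega$ with $(dd^cU)^n\geq(dd^c\Psi)^n$. Given a compact
set $L\subset\Omega$ and $\kappa>0$, there is an $\iota>0$ with the
following property. If $U',\psi\in\psh(\Omega)$ satisfy
\[
|U'-U|\leq\iota,\qquad \la dd^c\psi\ra^n\geq(dd^cU')^n,\qquad
\limsup_{z\to\partial\Omega}(\psi-\Psi)\leq0,
\]
then $\psi\leq\Psi+\kappa$ on $L$.
\end{lma}

\begin{proof}
Let $\iota\leq1$, $v=\max(\psi,\Psi)$, and $e=v-\Psi$. By the maximum
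principle $|v|\leq\sup|\Psi|$. Apply \eqref{xing} with $u=\Psi+s$ and
$b=|z|^2/\sup_\Omega|z|^2$, and integrate over $s>0$. We get
\[
c\int_\Omega e^{n+1}\,dV+\int_\Omega e(1-b)(dd^cv)^n\leq
\int_\Omega e(1-b)(dd^c\Psi)^n,
\]
where $c>0$ only depends on $\Omega$. Let $0\leq\chi\leq1$ be a test
function on $\Omega$ that is $1$ on the support of $(dd^c\Psi)^n$, and
let $\xi=\chi(1-b)e$. By \eqref{local}, $(dd^cv)^n\geq(dd^cU')^n$ on
$\{e>0\}$. Hence
\[
c\int_\Omega e^{n+1}\,dV\leq
\int_\Omega\xi\big((dd^cU)^n-(dd^cU')^n\big)
=\int_\Omega(U-U')\,dd^c\xi\wedge S,
\]
where $S=\sum_{j=0}^{n-1}(dd^cU)^j\wedge(dd^cU')^{n-1-j}$.

Differences of bounded psh functions form an algebra, since
$2pq=(p+q)^2-p^2-q^2$ and squares of non-negative psh functions are
psh. Thus $\xi$ is a difference of two psh functions that are bounded
independently of $\psi$, and it has support in $\supp\chi$. This
justifies the integration by parts, and the Chern-Levine-Nirenberg
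inequalities give $\int e^{n+1}dV\leq C\iota$ with $C$ independent of
$\psi$ and $U'$.

Now fix $r>0$ so that the balls $B(x,r)$, $x\in L$, lie in $\Omega$
and $\Psi\leq\Psi(x)+\kappa/2$ on each of them. Since
$\psi\leq\Psi+e$, the sub-mean value inequality yields
$\psi(x)\leq\Psi(x)+\kappa/2+C'\iota^{1/(n+1)}$ for $x\in L$, and it
remains to choose $\iota$ small.
\end{proof}

\section{Twisted truncations}\label{sectrunc}

Let $\Di\subset\C_\zeta$ be the unit disc and $\B\subset\C^{n-1}_w$ the
unit ball. Given $\delta>0$, consider on
$\overline\Di\times\overline\B$ the functions
\[
a=\log|\zeta|^2,\qquad g=\max(a,\delta\log|w|^2).
\]
For $s>0$ let $\Omega_s=\{g<-s\}$. This is the product of a disc and a
ball, it is relatively compact in $\Di\times\B$, and $g=-s$ on its
boundary.

In this section $H=H(\zeta)$ is harmonic in $\Di$, and continuous and
strictly negative on $\overline\Di$. For $M>0$ let
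\begin{equation}\label{Psi}
\Psi=\max(Mg,H).
\end{equation}
Then $\Psi$ is continuous on $\overline\Di\times\overline\B$ and psh in
the interior. It is the truncation of $M\delta\log|w|^2$ against
$v=\max(Ma,H)$. As \eqref{twist} suggests, its Monge-Amp\`ere measure
sits over the support of $dd^cv$.

\begin{lma}\label{support}
The measure $(dd^c\Psi)^n$ is supported on the compact set where
$Ma=M\delta\log|w|^2=H$.
\end{lma}

\begin{proof}
The function $\Psi$ is the maximum of $Ma$, $M\delta\log|w|^2$, and
$H$. Near a point outside the set in question one of the three can be
omitted, and if $\zeta=0$ at that point we omit $Ma$. If the second one
is omitted, then $\Psi$ only depends on $\zeta$. Otherwise we can write
locally
\[
\Psi=M\delta\max(\log|w|^2,\log|F|^2)
=M\delta\log|F|^2+M\delta\max(\log|w/F|^2,0),
\]
where $F(\zeta)$ is holomorphic and non-vanishing. In both cases $\Psi$
is, up to a pluriharmonic function, independent of one of the
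variables in a holomorphic coordinate system. Hence $(dd^c\Psi)^n=0$
there.
\end{proof}

Near the center of $\Di$ the function $\Psi$ varies between $H$ and $0$
as $w$ runs through $\B$, and in a sum of many such functions these
variations would add up. The next lemma removes them without losing
any of the measure.

\begin{lma}\label{block}
Assume that $0<\kappa\leq\eta$, $s>0$, and $-\eta\leq H<0$. Let
$\lambda=2\eta/s$ and $M=2\lambda\eta/\kappa$, define $\Psi$ by
\eqref{Psi}, and let
\[
\Phi=\max(\Psi+\lambda a,\,H-\kappa).
\]
If $s'\in(0,s)$ is small enough, then for every $\delta>0$ the
following hold.
\begin{enumerate}
\item $\Psi=H$ on $\overline\Omega_s$, and $\Psi\geq-\kappa$ on
$\partial\Omega_{s'}$.
\item $(dd^c\Psi)^n$ has compact support in $\Omega_{s'}$, and
$(dd^c\Phi)^n\geq(dd^c\Psi)^n$.
\item $-2\eta\leq\Phi\leq0$. Moreover, $\Phi=H-\kappa$ where $a\leq-s$,
and $\Phi\geq-\kappa$ where $a\geq-s'$.
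\end{enumerate}
\end{lma}

\begin{proof}
Assume that $(M+\lambda)s'<\min(\kappa,\min|H|)$. Part (1) holds since
$Ms\geq\eta$ and $Ms'<\kappa$.

By Lemma \ref{support}, on the support of $(dd^c\Psi)^n$ we have
$Mg=H<-Ms'$ and $\lambda a=\lambda H/M\geq-\kappa/2$. Since
$\Psi\geq H$, it follows that $\Phi=\Psi+\lambda a$ in a neighborhood
of this support, and $a$ is pluriharmonic there. This proves (2).

Clearly $H-\kappa\leq\Phi\leq0$. If $a\leq-s$, then
$\Psi+\lambda a\leq-2\eta\leq H-\kappa$. Finally
$\Phi\geq(M+\lambda)a$, and (3) follows.
\end{proof}

\section{Analytic discs}\label{secdisc}

Let $\sigma$ be normalized arc length on $\T=\partial\Di$. For a
continuous function $\rho$ on $\overline\Di$, let $P[\rho]$ be the
harmonic extension of $\rho|_\T$ and let
\[
G[\rho]=\rho-P[\rho].
\]
Note that $G[\rho]$ is continuous, vanishes on $\T$, and satisfies
$|G[\rho]|\leq2\sup|\rho|$.

By a \emph{disc} we mean a holomorphic map $f$ from a neighborhood of
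$\overline\Di$ to $X$. For a smooth closed real $(1,1)$-form $\gamma$
let
\[
T_f(\gamma)=\int_\Di\log\frac1{|\zeta|^2}\,f^*\gamma.
\]
If $f^*\gamma=dd^c\rho$, then by Jensen's formula
\begin{equation}\label{jensen}
T_f(\gamma)=\int_\T\rho\,d\sigma-\rho(0)=-G[\rho](0).
\end{equation}

Magn\'usson extended the Poletsky-Rosay formula to $\gamma$-psh
functions, where $\gamma$ is a difference of closed positive currents.
We use the following special case.

\begin{prop}[{\cite[Theorem~1.1]{M}}]\label{magnusson}
For each smooth closed real $(1,1)$-form $\gamma$ and each $x\in X$,
\[
V_\gamma(x)=\inf\{T_f(\gamma): f\text{ is a disc with }f(0)=x\}.
\]
If there are no $\gamma$-psh functions, then both sides are $-\infty$.
\end{prop}

\begin{remark}
For Theorems \ref{thmA} and \ref{thmB} we only need the case when
$\gamma$ is a negative multiple of $\omega$, and this follows already
from \cite{R}. Indeed, let $v\in\psh(X,\omega)$ be finite at $x$ and
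$-\infty$ at some other point. By \cite{R}, the infimum of
$\int v\circ f\,d\sigma$ over discs with a given center is a psh
function of the center or identically $-\infty$. Since $X$ is compact
it must be $-\infty$. As $v(x)\leq\int v\circ f\,d\sigma+T_f(\omega)$
when $f(0)=x$, the numbers $T_f(\omega)$ are unbounded.
\end{remark}

\subsection{Simple discs}

It will be convenient to work with discs that lie in a product chart.

\begin{df}
A disc $f$ is \emph{simple} if there are a domain $Y\subset\C$, an open
holomorphic embedding $\Pi\colon Y\times\B\to X$, and a non-constant
polynomial $h$ with $h(\overline\Di)\subset Y$, such that
$f(\zeta)=\Pi(h(\zeta),0)$.
\end{df}

\begin{lma}\label{simple}
Let $\mathcal V$ be a finite-dimensional space of smooth closed real
$(1,1)$-forms. For each disc $f$ there are simple discs $f_j$ such that
$f_j(0)\to f(0)$ and $T_{f_j}\to T_f$ on $\mathcal V$.
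\end{lma}

\begin{proof}
By \cite[Corollary~1]{S}, a Stein submanifold of a complex manifold has
a neighborhood that is biholomorphic to a neighborhood of the zero
section of its normal bundle. Over an open Riemann surface this bundle
is trivial.

Apply this to the graph of $f$ in $\C\times X$. We get defining
functions $y=(y_1,\ldots,y_n)$ for the graph such that $(\zeta,y)$ are
coordinates near its part over $\overline\Di$. Let $\Gamma(\zeta,y)$ be
the projection to $X$ in these coordinates. Then
$\Gamma(\zeta,0)=f(\zeta)$, and each $\Gamma(\zeta,\cdot)$ is locally
biholomorphic. For small $b,c\in\C^n$ let
$f_{b,c}(\zeta)=\Gamma(\zeta,b+c\zeta)$. As functions of $(b,c)$, both
$f_{b,c}'(\zeta)\in TX$ and
$(f_{b,c}(\zeta),f_{b,c}(\zeta'))\in X\times X$, for $\zeta\neq\zeta'$,
are submersions. The zero section of $TX$ and the diagonal of
$X\times X$ have codimension $n\geq2$. By Sard's theorem, almost every
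$f_{b,c}$ is therefore an immersion for which the pairs
$\zeta\neq\zeta'$ with the same image are isolated. Since an immersion
is locally injective, there are only finitely many such pairs in
$\overline\Di\times\overline\Di$. We may thus assume that $f$ is an
immersion that is injective on $\Di\setminus Z$, where $Z\subset\Di$ is
finite. After a small translation of $\zeta$ we may also assume that
$0\notin Z$.

Let $\pi\colon\Di\to\Di\setminus Z$ be the universal covering, with
$\pi(0)=0$. Its radial limits lie in $\T\cup Z$, and by the Riesz
uniqueness theorem almost all of them lie in $\T$. Thus $\pi$ is an
inner function vanishing at $0$, and so its boundary map preserves
$\sigma$. By \eqref{jensen} and dominated convergence,
$T_{f\circ\pi(r\,\cdot)}\to T_f$ on $\mathcal V$ as $r\to1$.

It remains to approximate $\pi(r\,\cdot)$ by Taylor polynomials $h$ and
to see that $f\circ h$ is simple. Choose domains
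$h(\overline\Di)\subset Y\Subset Y'\Subset\Di\setminus Z$. Then $f$
embeds $Y'$ as a Stein submanifold of an open subset of $X$, and a
second application of \cite{S} gives $\Pi$.
\end{proof}

\subsection{Lacunary reparametrizations}

A high frequency perturbation of a disc changes the potential
$G[\rho\circ B]$, away from $\T$, by essentially a negative harmonic
function.

\begin{lma}\label{frequency}
Let $B$ be a polynomial, let $b$ be a Laurent polynomial, and let
$B^\nu=B+\zeta^\nu b$. Let $L\subset\C$ be a compact set that contains
$B(\overline\Di)$, the sets $B^\nu(\overline\Di)$ for large $\nu$, and
the discs $B(\zeta)+b(\zeta)\overline\Di$, $\zeta\in\T$. If $\rho$ is
continuous on $L$, then
\[
G[\rho\circ B^\nu]-G[\rho\circ B]\to-P[c],\quad\nu\to\infty,
\]
locally uniformly in $\Di$, where
\[
c(\zeta)=\int_\T\rho\big(B(\zeta)+\xi b(\zeta)\big)\,d\sigma(\xi)
-\rho\big(B(\zeta)\big),\quad\zeta\in\T.
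\]
\end{lma}

\begin{proof}
The functions $e_\nu=\rho\circ B^\nu-\rho\circ B$ are uniformly bounded
and tend to $0$ locally uniformly in $\Di$. The image of $\sigma$ under
$\zeta\mapsto(\zeta,\zeta^\nu)$ tends weakly to $\sigma\otimes\sigma$,
as one sees by testing on monomials. Hence $P[e_\nu]\to P[c]$ pointwise
in $\Di$. Since these harmonic functions are uniformly bounded, the
convergence is locally uniform.
\end{proof}

By repeating such perturbations one can go from a constant map to an
almost inner function in small steps, cf.\ \cite{Al}.

\begin{lma}\label{inner}
Let $0<\alpha<1/2$. Let $B_0=0$, of degree $0$, and for $k\geq1$ let
\begin{equation}\label{Bk}
B_k=B_{k-1}+\zeta^{\nu_k}b_k,\qquad
b_k(\zeta)=\alpha\Big(1-B_{k-1}(\zeta)\overline{B_{k-1}(1/\bar\zeta)}\Big),
\end{equation}
where $\nu_k>2\deg B_{k-1}$ are arbitrary integers. Then the $B_k$ are
polynomials with $B_k(0)=0$. On $\T$ we have $0<b_k\leq\alpha$ and
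$|B_{k-1}|+b_k<1$, and on $\overline\Di$ we have $|B_k|<1$ and
$|B_k-B_{k-1}|\leq\alpha$. Moreover, if $\rho$ is smooth near
$\overline\Di$, then
\begin{equation}\label{almost}
\Big|\int_\T\rho\circ B_N\,d\sigma-\int_\T\rho\,d\sigma\Big|\leq
\frac{\sup_\Di|\rho_{\zeta\bar\zeta}|}{\alpha\sqrt N}.
\end{equation}
\end{lma}

\begin{proof}
All monomials in $\zeta^{\nu_k}b_k$ have degree larger than
$\deg B_{k-1}$, and $b_k=\alpha(1-|B_{k-1}|^2)$ on $\T$. The assertions
before \eqref{almost} follow by induction and the maximum principle.

Let $x_k=\int(1-|B_k|^2)\,d\sigma$. By orthogonality and the
Cauchy-Schwarz inequality,
\[
x_{k-1}-x_k=\int b_k^2\,d\sigma\geq\alpha^2x_{k-1}^2.
\]
Summing over $k\leq N$ we get $N\alpha^2x_N^2\leq1$. Since
$P[\rho]\circ B_N$ is harmonic and $B_N(0)=0$, the left hand side of
\eqref{almost} equals $|\int G[\rho]\circ B_N\,d\sigma|$. By the
maximum principle
$|G[\rho]|\leq(1-|\zeta|^2)\sup|\rho_{\zeta\bar\zeta}|$, and
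\eqref{almost} follows.
\end{proof}

\section{Perturbation of K\"ahler forms}\label{secpert}

We now prove the estimate behind \eqref{est} for a single disc.

\begin{prop}\label{key}
Let $\omega_1,\ldots,\omega_m$ be K\"ahler forms, let $\Theta$ be a
bounded subset of a finite-dimensional space of smooth closed real
$(1,1)$-forms, let $f$ be a simple disc, and let $\tau>0$. Then there
are a compact set $K\subset X$, smooth functions $v_i$ with support in
$K$, and an $\iota>0$, such that the following hold.
\begin{enumerate}
\item $dd^cv_i+\omega_i$ is K\"ahler, $|v_i|\leq5\tau$, and
$\int_K\omega_i^n<\tau$.
\item Assume that $u_i\in\psh(X,\omega_i)$ and $|u_i-v_i|\leq\iota$. If
$\theta\in\Theta$, and $\psi\leq0$ is a $\theta$-psh function such that
$\la dd^c\psi+\theta\ra^n\geq\1_K(dd^cu_i+\omega_i)^n$ for all $i$,
then
\[
\psi\big(f(0)\big)\leq T_f(\theta-\omega_1-\cdots-\omega_m)+3\tau.
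\]
\end{enumerate}
\end{prop}

\begin{proof}
We first construct continuous $\omega_i$-psh functions $v_i$, and
smooth them at the end.

Write $f=\Pi(h,0)$ and identify $Y\times\B$, with coordinates $(z,y)$,
with its image in $X$. Since $Y\times\B$ is Stein and has trivial
second cohomology, there are smooth functions on it such that
$\omega_i=dd^c\rho_i$ and $\theta=dd^c\rho_\theta$, where $\rho_\theta$
depends linearly on $\theta$. The family $\mathcal R$ of all $\rho_i$
and all $\rho_\theta$, $\theta\in\Theta$, is bounded in $C^2$ on compact
sets. We write $\rho(z)$ for $\rho(z,0)$. Note that $\rho_i(z)$ is
strictly subharmonic.

Fix open sets $h(\overline\Di)\subset Y_0\Subset Y_1\Subset Y$ and a
test function $0\leq\chi(z)\leq1$ on $Y_1$ that is $1$ on $Y_0$. After
decreasing $\tau$ we may assume that
\begin{equation}\label{cutoff}
4\tau\,dd^c\chi\leq\omega_i\quad\text{on }Y\times\tfrac12\B.
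\end{equation}
Choose $r>0$ so that if $z\in h(\overline\Di)$ and $|z'-z|\leq r$, then
$z'\in Y_0$ and
\begin{equation}\label{radius}
|\rho(z')-\rho(z)|\leq\tau,\quad\rho\in\mathcal R.
\end{equation}
By strict subharmonicity there is an $\eta>0$ such that
\begin{equation}\label{eta}
\int_\T\rho_i(z+r\xi)\,d\sigma(\xi)-\rho_i(z)\geq15\eta,\quad
z\in h(\overline\Di),\ i=1,\ldots,m.
\end{equation}
Note that $15\eta\leq\tau$. Choose $\alpha\in(0,1/2)$ so that the values
of each $\rho_i\circ h$ at two points of $\overline\Di$ at distance at
most $\alpha$ differ by at most $\eta/2$. By \eqref{jensen} and
\eqref{almost} we can then fix $N$ so that, for any choice of exponents
in \eqref{Bk},
\begin{equation}\label{N}
\Big|(T_{f\circ B_N}-T_f)\Big(\theta-\sum_i\omega_i\Big)\Big|\leq\tau,
\quad\theta\in\Theta.
\end{equation}
Finally, let $J=mN$ and $\kappa=\eta/J$.

\smallskip
\noindent\emph{Step 1. The truncations.}
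We write each $j\in\{1,\ldots,J\}$ as $j=(k-1)m+i$ with
$1\leq k\leq N$ and $1\leq i\leq m$, and let $I_i$ be the set of $j$
with a given $i$. We will choose the exponents $\nu_k$ in \eqref{Bk}
together with numbers $1=s_1>s_2>\cdots>s_{J+1}>0$. Let
$t_k=s_{(k-1)m+1}$ and
\[
d_j=G[\rho_i\circ h\circ B_k]-G[\rho_i\circ h\circ B_{k-1}].
\]
Then $|d_j|\leq\eta$ by the choice of $\alpha$.

Assume that $B_{k-1}$ and $t_k$ have been chosen, and consider the $m$
indices $j$ that belong to this $k$. By Lemma \ref{frequency}, with
$L=\overline\Di$, $d_j$ tends locally uniformly to a harmonic function
$H_j=-P[c_j]$ as $\nu_k\to\infty$. Here $c_j$ is continuous and
$0<c_j\leq\eta$, since $b_k\neq0$ on $\T$ and $\rho_i\circ h$ is
subharmonic but not harmonic on any open set. Fix $\nu_k$ so large that
\begin{equation}\label{inside}
|d_j-H_j|\leq\kappa\quad\text{where }a\leq-t_k.
\end{equation}
For these $j$, in increasing order, apply Lemma \ref{block} to $H=H_j$
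and $s=s_j$. We get functions $\Psi_j$ and $\Phi_j$, and we let
$s_{j+1}$ be an admissible value of $s'$. The last of these numbers is
$t_{k+1}$, and since $d_j=0$ on $\T$ we can take it so small that, for
the same $m$ indices,
\begin{equation}\label{outside}
|d_j|\leq\kappa\quad\text{where }a\geq-t_{k+1}.
\end{equation}
This completes the induction. The functions $\Psi_j$ and $\Phi_j$
depend on the parameter $\delta$, which is still free, but none of the
choices made so far does.

By \eqref{inside}, \eqref{outside}, and Lemma \ref{block} (3),
$|\Phi_j-d_j|$ is at most $3\eta$ over the annulus $-t_k<a<-t_{k+1}$
and at most $2\kappa$ elsewhere. These annuli are disjoint, and
$\sum_{j\in I_i}d_j=G[\rho_i\circ h\circ B_N]$. Hence, for every
$\delta$,
\begin{equation}\label{sum}
\Big|\sum_{j\in I_i}\Phi_j-G[\rho_i\circ h\circ B_N]\Big|
\leq3\eta+2N\kappa\leq5\eta
\quad\text{on }\overline\Di\times\overline\B.
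\end{equation}

\smallskip
\noindent\emph{Step 2. The tube.}
To make room for gluing at the boundary of the disc we take one longer
step. For $\nu>\deg(h\circ B_N)$ let
\[
Q=h\circ B_N+r\zeta^\nu,\qquad
d_i^*=G[\rho_i\circ Q]-G[\rho_i\circ h\circ B_N].
\]
Then $Q(0)=h(0)$, $Q(\overline\Di)\subset Y_0$, and $|d_i^*|\leq2\tau$ by
\eqref{radius}. By Lemma \ref{frequency} and \eqref{eta} there are
harmonic functions $H_i^*\leq-15\eta$, continuous on $\overline\Di$,
such that for a large $\nu$, which we now fix,
\begin{equation}\label{last}
|d_i^*-H_i^*|\leq\eta\quad\text{where }a\leq-s_{J+1}.
\end{equation}

Since $Q$ is a non-constant polynomial, $W=Q^{-1}(Y_1)$ is a bounded
open neighborhood of $\overline\Di$, and $Q(\partial W)\subset\partial
Y_1$. For $\epsilon>0$ the map
\[
F(\zeta,w)=\big(Q(\zeta)+\epsilon w_1,\ \epsilon\zeta,\ \epsilon
w_2,\ldots,\epsilon w_{n-1}\big)
\]
is an automorphism of $\C^n$; here we use that $n\geq2$. As
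$\epsilon\to0$ it tends to $(Q(\zeta),0)$, uniformly on
$\overline W\times\overline\B$. We can therefore fix $\epsilon$ so that
$K=F(\overline W\times\overline\B)$ is contained in $Y\times\frac12\B$,
$\int_K\omega_i^n<\tau$, $\chi\circ F=1$ on
$\overline\Di\times\overline\B$, $\chi\circ F=0$ near
$\partial W\times\overline\B$, and
\begin{equation}\label{thin}
|\rho\circ F-\rho\circ Q|\leq\eta\quad\text{on }
\overline\Di\times\overline\B,\quad\rho\in\mathcal R.
\end{equation}

Let $\beta(w)\leq0$ be a function with compact support in $\B$ that is
smooth outside $0$ and equal to a positive multiple of $\log|w|^2$
near $0$. After multiplying it by a small constant we may assume that
it is $F^*\omega_i$-psh on $W\times\B$ for all $i$. We now fix $\delta$
so small that
\begin{equation}\label{delta}
\beta\leq-4\tau\quad\text{on }\Omega_{s_{J+1}}.
\end{equation}
This is possible since $\log|w|^2<-s_{J+1}/\delta$ there.

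\smallskip
\noindent\emph{Step 3. Gluing.}
The function
\[
q_i=\sum_{j\in I_i}\Phi_j+H_i^*+P[\rho_i\circ Q]-\rho_i\circ F
\]
is continuous on $\overline\Di\times\overline\B$ and $F^*\omega_i$-psh in
the interior. By \eqref{sum} and \eqref{thin},
$|q_i-(H_i^*-d_i^*)|\leq6\eta$. In view of \eqref{last} it follows that
\begin{equation}\label{q}
q_i<3\tau,\qquad q_i\leq-9\eta\ \text{ where }|\zeta|=1,\qquad
q_i\geq-7\eta\ \text{ on }\Omega_{s_{J+1}}.
\end{equation}
Define $v_i$ on $F(W\times\B)$ by
\[
v_i\circ F=\max\big(q_i-3\tau,\ -(3\tau+8\eta)\,\chi\circ F,\ \beta\big),
\]
where the first entry is omitted when $|\zeta|\geq1$. All entries are
non-positive and $F^*\omega_i$-psh; for the second one this follows from
\eqref{cutoff}, since $3\tau+8\eta\leq4\tau$. By \eqref{q} the first
entry is smaller than the second one near $|\zeta|=1$, so $v_i$ is
continuous and $\omega_i$-psh. Near each boundary point of $W\times\B$
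the second or the third entry vanishes. Thus $v_i$ extends by zero to a
function in $\Cc(X,\omega_i)$ with support in $K$, and
$-4\tau\leq v_i\leq0$.

By \eqref{delta} and \eqref{q}, the first entry is the largest one on
$\Omega_{s_{J+1}}$. There $U_i=(\rho_i+v_i)\circ F$ differs from
$\sum_{j\in I_i}\Phi_j$ by a pluriharmonic function. Lemma \ref{block}
(2) therefore gives
\[
(dd^cU_i)^n\geq(dd^c\Phi_j)^n\geq(dd^c\Psi_j)^n\quad\text{on }
\Omega_{s_{J+1}},\quad j\in I_i.
\]
For each $i$ and $j\in I_i$ we can thus apply Lemma \ref{stable} to
$\Omega=\Omega_{s_{j+1}}$, $\Psi=\Psi_j$, $U=U_i$,
$L=\overline\Omega_{s_j}$, and $\kappa$. Let $\iota$ be the smallest of
the resulting $J$ constants.

\smallskip
\noindent\emph{Step 4. The estimate.}
Let $u_i$, $\theta$, and $\psi$ be as in (2). Put
$U_i'=(\rho_i+u_i)\circ F$ and
\[
\tilde\psi=(\psi+\rho_\theta)\circ F-P[\rho_\theta\circ Q]-\eta.
\]
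Then $|U_i'-U_i|\leq\iota$, the function $\tilde\psi$ is psh on
$\Di\times\B$, and $\la dd^c\tilde\psi\ra^n\geq(dd^cU_i')^n$ there for all
$i$. By \eqref{thin}, $\tilde\psi\leq0$ on $\T\times\B$, and so
$\tilde\psi\leq0$ on $\Di\times\B$ by the maximum principle in $\zeta$.

We claim that for $j=J+1,J,\ldots,1$,
\begin{equation}\label{chain}
\tilde\psi\leq\sum_{l=j}^J(H_l+2\kappa)\quad\text{on }\Omega_{s_j}.
\end{equation}
We have just seen this for $j=J+1$. If it holds for $j+1$, then
\[
\psi'=\tilde\psi-\sum_{l=j+1}^J(H_l+2\kappa)-\kappa
\]
is at most $-\kappa$ on $\Omega_{s_{j+1}}$, whereas $\Psi_j\geq-\kappa$
on the boundary of this set. Since the $H_l$ are pluriharmonic, $\psi'$
is psh and has the same non-pluripolar measure as $\tilde\psi$. By the
choice of $\iota$ and Lemma \ref{block} (1),
$\psi'\leq\Psi_j+\kappa=H_j+\kappa$ on $\overline\Omega_{s_j}$. This
proves \eqref{chain}.

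Let us evaluate \eqref{chain}, for $j=1$, at the origin. By
\eqref{inside} and \eqref{jensen},
\[
\tilde\psi(0)\leq\sum_{j=1}^J\big(d_j(0)+3\kappa\big)
=-\sum_iT_{f\circ B_N}(\omega_i)+3\eta.
\]
On the other hand $F(0)=f(0)$, and so by \eqref{jensen} and
\eqref{radius},
\[
\tilde\psi(0)=\psi\big(f(0)\big)+G[\rho_\theta\circ Q](0)-\eta
\geq\psi\big(f(0)\big)-T_{f\circ B_N}(\theta)-\tau-\eta.
\]
Together with \eqref{N} and $4\eta\leq\tau$, this gives the inequality
in (2).

\smallskip
\noindent\emph{Step 5. Smoothing.}
Part (2) remains true if we enlarge $K$, change $v_i$ by at most
$\iota/2$, and replace $\iota$ by $\iota/2$. Let $K'$ be a compact
neighborhood of $K$ with $\int_{K'}\omega_i^n<\tau$. It is then enough
to approximate $v_i$ uniformly by smooth strictly $\omega_i$-psh
functions with support in $K'$.

Let $v=(1-s)v_i$ with $s>0$ small, so that
$dd^cv+\omega_i\geq s\omega_i$. Let $0\leq\chi'\leq1$ be smooth, equal to
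$1$ near $K$, and supported in the interior of $K'$. Take $e>0$ so
small that $2e\,dd^c\chi'\geq-s\omega_i/4$. By Richberg's theorem there
is a smooth $v'$ with $|v'-v|<e/4$ and
$dd^cv'+\omega_i\geq s\omega_i/2$. A sufficiently sharp regularized
maximum of $v$ and $v'+e(2\chi'-1)$ equals the second function near
$K$, and equals $v=0$ outside $\supp\chi'$. Since $v=0$ outside $K$, it
is smooth. It is strictly $\omega_i$-psh and differs from $v$ by at
most $2e$.
\end{proof}

\section{Generic potentials}\label{secgen}

Since the estimate in Proposition \ref{key} is stable under uniform
perturbations, Baire's theorem lets us impose it for countably many
discs at once.

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\mathcal V$ be a finite-dimensional normed space of smooth closed
real $(1,1)$-forms that contains the $\omega_i$ and a representative of
each class in $H^{1,1}(X,\mathbf R)$. If $b$ is smooth, then replacing
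$(\theta,\psi)$ by $(\theta+dd^cb,\psi-b)$ leaves \eqref{dom} unchanged
and alters $\psi_*$ and $V_\gamma$ by bounded amounts. By the
$dd^c$-lemma it is thus enough to consider $\theta\in\mathcal V$ and
$\psi\leq0$. By Lemma \ref{simple} there is a sequence of simple discs
$f_p$, $p\geq1$, such that the closure of the set of points
$(f_p(0),T_{f_p})$ in $X\times\mathcal V^*$ contains $(f(0),T_f)$ for
every disc $f$.

Let $\mathcal P=\prod_i\Cc(X,\omega_i)$. By Richberg's theorem the subset
$\mathcal H$ of tuples of smooth strictly $\omega_i$-psh functions is
dense. For positive integers $p$ and $R$, let $\mathcal U_{p,R}$ be the
set of $u\in\mathcal P$ for which there is a compact set $K$ with the
following two properties. First, $\mu_i(K)<1/R$ for all $i$. Second, if
$\theta\in\mathcal V$, $\|\theta\|\leq R$, and $\psi\leq0$ is a
$\theta$-psh function with $\la dd^c\psi+\theta\ra^n\geq\1_K\mu_i$ for
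all $i$, then
\begin{equation}\label{center}
\psi\big(f_p(0)\big)\leq T_{f_p}(\gamma)+\sum_i\osc_Xu_i+1.
\end{equation}

We claim that the interior of $\mathcal U_{p,R}$ is dense. Take
$u^0\in\mathcal H$ and apply Proposition \ref{key} to the forms
$\omega_i'=dd^cu_i^0+\omega_i$, the ball of radius $R$ in $\mathcal V$,
the disc $f_p$, and a small $\tau<1/R$. The measures
$(dd^cv_i+\omega_i')^n$ and $(\omega_i')^n$ have the same total mass and
agree outside $K$. Hence
\begin{equation}\label{mass}
\int_K(dd^cv_i+\omega_i')^n=\int_K(\omega_i')^n<\tau.
\end{equation}
Monge-Amp\`ere measures converge weakly under uniform convergence of
the potentials, and $K$ is compact. Thus $\mu_i(K)<1/R$ for all $u$ in
a neighborhood of $u^0+v$. By \eqref{jensen},
$|T_{f_p}(dd^cu_i^0)|\leq\osc_Xu_i^0$. If $\tau$ and the neighborhood are
small, then \eqref{center} therefore follows from Proposition \ref{key}
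(2). We conclude that $u^0+v\in\mathcal H$ is an interior point of
$\mathcal U_{p,R}$. Since $|v_i|\leq5\tau$, the claim follows.

By Baire's theorem a generic $u$ belongs to all $\mathcal U_{p,R}$. Fix
such a $u$, with corresponding compact sets $K_{p,R}$. Given
$\epsilon>0$, take an integer $R_0>1/\epsilon$ and let
\[
E=\bigcup_{p,l\geq1}K_{p,\,2^{p+l}R_0}.
\]
Then $\mu_i(E)<\epsilon$. If $\theta\in\mathcal V$ and $\psi\leq0$ satisfy
\eqref{dom}, then by taking $l$ large we see that \eqref{center} holds
for every $p$. By the choice of the sequence $f_p$,
\[
\psi_*\big(f(0)\big)\leq T_f(\gamma)+\sum_i\osc_Xu_i+1
\]
for every disc $f$. Now \eqref{est} follows from Proposition
\ref{magnusson}.

For the last statement, add to the uniform distance on $\mathcal P$ the
total variation distances between the Monge-Amp\`ere measures. The new
metric is also complete. Let $\mathcal P'$ be the closure of $\mathcal H$
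with respect to it. The measures $\mu_i$ of any $u\in\mathcal P'$ are
absolutely continuous. By \eqref{mass}, the new distance between $u^0$
and $u^0+v$ is $O(\tau)$. Thus each $\mathcal U_{p,R}$ contains a dense
open subset of $\mathcal P'$, and Baire's theorem gives a
$u\in\mathcal P'$ that belongs to all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Apply Theorem \ref{thmD} with $m=1$ and $\omega_1=\omega$, and take $u$
so that $\mu_1=(dd^cu+\omega)^n$ is absolutely continuous. Given $A>1$,
choose $E$ with $\mu_1(E)$ so small that
\[
c=\frac{\mu_1(X)-A\mu_1(E)}{\mu_1(X)-\mu_1(E)}\in[A^{-1},1].
\]
Then $\mu=(A\1_E+c\1_{X\setminus E})\mu_1$ has mass $\int_X\omega^n$ and
satisfies the required inequalities. If $\varphi$ solves \eqref{ma},
then \eqref{dom} holds for $\psi=A^{-1/n}\varphi$ and
$\theta=A^{-1/n}\omega$. Since $\gamma=\theta-\omega$ is a negative
multiple of $\omega$, $V_\gamma\equiv-\infty$. Thus
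$\varphi_*\equiv-\infty$, which means that $\varphi$ is nowhere locally
bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Multiplication by $c>0$ is a homeomorphism from $\Cc(X,\omega)$ to
$\Cc(X,c\omega)$. Hence, for a generic pair $(u_1,u_2)$ and all positive
rational $c_1,c_2$, the pair $(c_1u_1,c_2u_2)$ has the property in
Theorem \ref{thmD} with $\omega_i=c_i\omega$.

Let $0<t<1$. Since $n\geq2$, $(1-t)^{1/n}+t^{1/n}>1$. We can thus find
such $c_i$ with $c_1^n\leq1-t$, $c_2^n\leq t$, and $c_1+c_2>1$. Then the
solution $\varphi$ to \eqref{ma} satisfies \eqref{dom} with
$\theta=\omega$. Again $\gamma=(1-c_1-c_2)\omega$ is a negative multiple
of $\omega$, and so $\varphi_*\equiv-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $u$ be as in Theorem \ref{thmD} with $m=1$ and $\omega_1=\omega$.
Since $\psi$ is bounded, \eqref{est} shows that $V_\gamma$ is bounded,
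where $\gamma=\theta-\omega$. Thus $S=dd^cV_\gamma+\gamma$ is a closed
positive current with bounded potentials, and
\[
\int_X\omega^n=\int_X(dd^c\psi+\theta)^n=\int_X(\omega+S)^n
\geq\int_X\omega^n+n\int_XS\wedge\omega^{n-1}.
\]
It follows that $S=0$, so that $[\theta]=[\omega]$. The conclusion is now
the uniqueness of solutions to \eqref{ma}.
\end{proof}

\end{document}
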